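\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{add}[thm]{Addendum}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ext}{Ext}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathcal R}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\lra}{\longrightarrow}
\renewcommand{\geq}{\geqslant}
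\renewcommand{\leq}{\leqslant}
\renewcommand{\:}{\colon}

\begin{document}
\title[Iterated $K$-theory converges to the sphere]{Iterated algebraic
$K$-theory converges to the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Taking the dimension of a module defines a ring map $K(R)\to R$ for every
commutative ring spectrum $R$, and hence a tower
$\dots\to K(K(R))\to K(R)\to R$.  We prove that its homotopy limit is the
sphere spectrum whenever $R$ is connective and $\Spec\pi_0R$ is connected.
No completion is needed.  In particular, each stable homotopy group of
spheres is a direct summand in a sufficiently high iterate of the algebraic
$K$-theory of any nonzero commutative ring.  For $R=ku$ the terms of the
tower are the ring completions of the rigs of $n$-vector spaces, so stable
cohomotopy is the limit of the theories of virtual $n$-vector bundles.
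\end{abstract}

\maketitle

\section{Introduction and main result}

Algebraic $K$-theory is expected to reveal more of the sphere spectrum $\bS$
each time it is applied.  The integers detect only the degree of a map.
Quillen \cite{Q} showed that $K(\Z)$ detects the image of $J$ in degrees
$4i-1$, and Mitchell \cite{Mi} showed that it has no chromatic information
above height one.  At the next level, Baas, Dundas and Rognes \cite{BDR}
proposed $2$-vector bundles as cocycles for a form of elliptic cohomology.
With Richter they constructed the ring completion of rig categories
\cite{BDRR1}, and used it in \cite{BDRR2} to identify the resulting theory
with $K(ku)$, which has height two by \cite{AR}, \cite{A}.  This pattern is
now known to continue: the $n$-fold iterate $K^n(\Z)$ has height exactly $n$
\cite{CMNN}, \cite{LMMT}, \cite{Y}, \cite{BSY}.

The height of a ring spectrum records which of its chromatic layers are
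nonzero.  It does not tell us which elements of $\pi_*\bS$ survive in it.
The strongest detection theorem for iterated $K$-theory that we know in the
literature is due to Angelini-Knoll \cite{AK}, who found part of the
$p$-primary $\beta$-family in $K(K(\bF_q))$, for $p\geq5$ and suitable $q$.
This leaves a basic question: does repeated categorification of linear
algebra eventually see all of the stable homotopy groups of spheres?

We show that it does, and that nothing else remains in the limit.  Forming
that limit requires maps between the iterates.

\begin{defn}\label{def:tower}
Let $R$ be a commutative ring spectrum, and let $K(R)$ be the connective
algebraic $K$-theory of perfect $R$-modules.  The \emph{dimension map} is
the map of commutative ring spectra
$$
d=d_R\: K(R)\lra THH(R)\lra R
$$
given by the trace followed by multiplication.  Put $K^0(R)=R$ and
$K^{n+1}(R)=K(K^n(R))$.  The maps $d_{K^n(R)}$ form the \emph{dimension
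tower}
$$
\dots\lra K^3(R)\lra K^2(R)\lra K(R)\lra R\,,
$$
and we write $d^n\: K^n(R)\to R$ for their composite.  For $k\geq1$ let
$N(k)=k(\lfloor\log_2k\rfloor+1)+1$.
\end{defn}

Thus $d$ takes a perfect module to the trace of its identity map.  The
transition map $d_{K^n(R)}$ should not be confused with $K^n(d_R)$.

\begin{thm}\label{thm:main}
Let $R$ be a connective commutative ring spectrum such that $\Spec\pi_0R$ is
nonempty and connected.  Then the unit map
$$
\bS\lra\holim_n K^n(R)
$$
is an equivalence.  More precisely, if $n\geq N(k)$, then
\begin{enumerate}
\item $\pi_j\bS\to\pi_jK^n(R)$ is split injective for all $j<k$, and
\item the image of $\pi_jK^{m+n}(R)\to\pi_jK^m(R)$ equals the image of
$\pi_j\bS$, for all $j\leq k$ and $m\geq0$.
\end{enumerate}
\end{thm}

\begin{add}\label{add:main}
Let $R$ be any nonzero commutative ring spectrum, and let $X=\lim X_i$ be
the profinite set of components of $\Spec K_0(R)$.  Then
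$\holim_nK^n(R)\simeq\colim_i\prod_{X_i}\bS$, and statement (1) holds for
$n>N(k)$.
\end{add}

Theorem~\ref{thm:main} is a counterpart to the chromatic convergence theorem
of Hopkins and Ravenel \cite[7.5.7]{Ra}.  For $R=\Z$ it also exhibits the
sphere as a limit of ring spectra of heights $0,1,2,\dots$, but the tower is
defined integrally and without reference to formal groups.  At the level of
homology the convergence is exponentially fast.

\begin{thm}\label{thm:range}
Let $p$ be a prime.
\begin{enumerate}
\item The map $d^n_*\: H_j(K^n(\Z);\bF_p)\to H_j(H\Z;\bF_p)$ is zero for
$0<j<(2p-2)p^n$.
\item The unit $\bS\to K^n(\Z)$ is split injective on the $E_2$-terms of the
mod $p$ Adams spectral sequences in all stems $\leq(2p-2)p^n-2$.
\item A nonzero element of $\pi_j\bS_{(p)}$ of Adams filtration at most $s$
has nonzero image in $\pi_jK^n(\Z)_{(p)}$, provided that $n\geq s\ell$ for
some $\ell$ with $p^\ell>j+1$.
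\end{enumerate}
\end{thm}

The following cases illustrate these results.

\begin{itemize}
\item
For $R=\bF_p$, $\Z$ or $\mathbb C$, Theorem~\ref{thm:main} recovers the
sphere spectrum from a single discrete ring.
\item
For $R=ku$ the spectrum $K^{n-1}(ku)$ is the ring completion of a rig $\V_n$
of $n$-vector spaces, see Corollary~\ref{cor:nvect}.  The limit $\bS$ is the
ring completion of the rig category of finite sets.  A virtual vector bundle
on a finite-dimensional complex is the iterated dimension of a virtual
$n$-vector bundle for every $n$ exactly when it comes from stable
cohomotopy, see Corollary~\ref{cor:bundles}.
\item
By Theorem~\ref{thm:range}(1), the subalgebra $A(n)$ of the Steenrod algebra
acts trivially on $H^0(K^n(\Z);\bF_p)$.  For $p=2$ and $n=1,2$ these are the
relations that define the cohomology of $ko$ and $tmf$, respectively.
\item
Mahowald's element $\eta_i\in\pi_{2^i}\bS$, for $i\geq3$, has Adams
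filtration two \cite{Ma}.  It is therefore detected in $K^{2i+2}(\Z)$.
\end{itemize}

We do not claim that $N(k)$ is optimal.  Our results concern finitely many
stems at each stage, so they do not settle the conjecture of \cite{AK},
which predicts that an entire Greek letter family is detected at one
prescribed stage.

\subsection{Outline of proof}
We compute no $K$-groups.  Apart from elementary facts about $K_0$, the
convergence proof uses only that the trace map is multiplicative and
invariant under rotation of the circle.  This implies that $d^n$ factors
through the homotopy fixed points of the $n$-torus $T$ acting on the higher
Hochschild homology $T\otimes R$.  That approach to iterated $K$-theory is
developed by Carlsson, Douglas and Dundas \cite{CDD} and by Rognes
\cite{Ro2}.  See Veen \cite{V} and Zha \cite{Z} for the chromatic behavior
of these fixed points.

Suppose that $\pi_0R=\Z$.  Then $H\Z\wedge R$ is an augmented algebra, and
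we may filter by the powers of its augmentation ideal.  The $w$-th layer of
$H\Z\wedge(T\otimes R)$ is built from configurations of $w$ points in $T$.
If such a configuration is invariant under the subgroup $T[p]$ of elements
of order dividing $p$, then $p^n$ divides $w$.  For all other $w$, Fourier
coefficients provide a nowhere vanishing section of a vector bundle whose
Euler class is nonzero modulo $p$, and this class annihilates the layer.  On
the other hand, $T$ acts trivially on $H\Z\wedge R$, so there the Euler
class acts injectively after localization at $p$.  Hence $d^n$ is constant
modulo the $p^n$-th power of the augmentation ideal, and that power is
highly connected.  An Adams resolution carries the conclusion from homology
to homotopy.

The use of Euler classes is that of the classical localization theorem
\cite[III.3]{tD}.  For one circle and rational coefficients, the argument is
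a form of Goodwillie's nil-invariance of periodic cyclic homology \cite{Go}.
For one circle modulo $p$, the special role of $p$-th powers is visible in
the work of Bruner and Rognes \cite{BR}.  What we add is a range that grows
with the rank of the torus and is uniform in $R$.  The uniformity allows us
to apply the estimate to the terms of the tower themselves.

\subsection{Plan}
Section~\ref{sec:vect} defines $n$-vector spaces and identifies their ring
completions.  It is needed only for the geometric interpretation.  In
section~\ref{sec:tower} we relate the dimension tower to tori and deal with
$\pi_0$.  Section~\ref{sec:euler} contains the lemmata on Euler classes,
from which the homological estimate is derived in section~\ref{sec:key}.
The results stated above are proved in section~\ref{sec:conv}, where
Theorem~\ref{thm:conv} is the general convergence statement.

We work with $\infty$-categories, and commutative means $E_\infty$.  An
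equivariant object is a functor on the classifying space of the group.  A
spectrum is $c$-connective if its homotopy groups vanish in degrees less
than $c$.  We write $\tau_{\leq k}$ and $\tau_{<k}$ for Postnikov
truncations.

\section{Higher vector spaces and their ring completions}\label{sec:vect}

A \emph{rig space} is a commutative algebra in $E_\infty$-spaces, for the
tensor product of \cite{GGN}.  Classifying spaces of commutative rig
categories are examples.  Group completion $M\mapsto\bar M$ is a symmetric
monoidal left adjoint with values in connective spectra.  It therefore takes
a rig space $\R$ to a commutative ring spectrum $\bar\R$, its \emph{ring
completion}, and it takes $\R$-modules to $\bar\R$-modules.  In this section
we assume that $\pi_0\bar\R=\Z$.

\begin{defn}
A map $P\to P'$ of finitely generated free $\R$-modules is \emph{weakly
invertible} if $\bar P\to\bar P'$ is an equivalence.  Let $\W_r$ be the
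$\infty$-category of free $\R$-modules of rank $r$ and weakly invertible
maps, and put
$$
\Vect(\R)=\coprod_{r\geq0}|\W_r|\,.
$$
Let $\V_1=\coprod_rBU(r)$ and $\V_{n+1}=\Vect(\V_n)$.  An \emph{$n$-vector
bundle} over a space $Y$ is a map $Y\to\V_n$, and a \emph{virtual $n$-vector
bundle} is a map $Y\to\Omega^\infty\bar\V_n$.
\end{defn}

Direct sum and tensor product make $\Vect(\R)$ a rig space.  Indeed,
$\coprod_r\W_r$ is the pullback of the rig $\infty$-category of free
$\R$-modules along the inclusion of the maximal subgroupoid of free
$\bar\R$-modules, and realization preserves finite products; see
\cite[\S\S7--8]{GGN}.  Since $\pi_0\Vect(\R)=\mathbb N$, the construction
can be iterated.  The space $\V_2$ is the classifying space for $2$-vector
bundles considered in \cite{BDR}.

For rig groupoids with faithful translations, the underlying equivalence in
the next proposition is the main theorem of \cite{BDRR2}.  The proof adapts
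the manipulation of elementary matrices in that paper to rig spaces.

\begin{prop}\label{prop:vect}
The ring completion of $\Vect(\R)$ is naturally equivalent to $K(\bar\R)$.
\end{prop}

\begin{proof}
Projective $\Z$-modules are free, so $K(\bar\R)$ is the ring completion of
$\coprod_rBGL_r(\bar\R)$ \cite[VI.7]{EKMM}, \cite[\S8]{GGN}.  Completion of
modules defines a map of rig spaces from $\Vect(\R)$ to this disjoint union.
By the group completion theorem it suffices to show that
$\colim_r|\W_r|\to\colim_rBGL_r(\bar\R)$ is an equivalence.

Put $L=\R^r$.  Let $\F_r$ be the $\infty$-category of pairs $(P,\varphi)$,
where $P\in\W_r$ and $\varphi\:\bar P\to\bar L$ is an equivalence.  As
$BGL_r(\bar\R)$ is an $\infty$-groupoid, $|\F_r|$ is the homotopy fiber of
$|\W_r|\to BGL_r(\bar\R)$.  It is thus enough to prove that
$$
s\:\F_r\lra\F_{2r}\,,\qquad(P,\varphi)\longmapsto(P\oplus L,\varphi\oplus\id)
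$$
is null-homotopic after realization.

Let $\Y$ be the $\infty$-category whose objects are the modules $Q$ under
$L$ that are equivalent to an inclusion $L\to P\oplus L$ with $P\in\W_r$,
and whose morphisms are the weakly invertible maps under $L$.  A morphism
$P\oplus L\to P'\oplus L$ consists of a map $f\:P\to P'$ in $\W_r$ and an
arbitrary map $h\:P\to L$.  The functor $\Y\to\W_r$ that takes $Q$ to the
cofiber $Q/L$ is a cartesian fibration, with cartesian lifts $(f,0)$.  Its
fiber over $P$ has one object up to equivalence, and the endomorphisms of
that object form the additive monoid $H=\Map(P,L)$.

Regard $L\oplus L$ as a module under $L$ by the diagonal.  Let $\X\to\Y$ be
the right fibration whose fiber over $Q$ is the space of weakly invertible
maps $\pi\:Q\to L\oplus L$ under $L$.  The difference
$\delta=\pr_1-\pr_2$ identifies the cofiber of the diagonal of $\bar L$ with
$\bar L$.  Hence $\delta\bar\pi$ induces an equivalence
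$\varphi\:\bar Q/\bar L\to\bar L$, and we get a functor
$$
u\:\X\lra\F_r\,,\qquad(Q,\pi)\longmapsto(Q/L,\varphi)
$$
between cartesian fibrations over $\W_r$.  A map $P\oplus L\to L\oplus L$
under $L$ is a pair $(a,b)\in H\times H$.  It is weakly invertible if and
only if $a-b$ is an equivalence, and $h\in H$ takes it to $(a+h,b+h)$.  On
realizations of the fibers over $P$, the functor $u$ is therefore the
restriction of
$$
(H\times H)_{hH}\lra(\bar H\times\bar H)_{h\bar H}\simeq\bar H
=\Map(\bar P,\bar L)
$$
to the components lying over equivalences.  The source is the cofiber of the
diagonal of $H$ in $E_\infty$-spaces.  It is grouplike, because
$(a,b)+(b,a)$ lies on the diagonal.  Since group completion preserves
cofibers, the displayed map is an equivalence.  Taking the colimit over $P$
shows that $|u|$ is an equivalence.

Finally, define $m\:\X\to\F_{2r}$ by
$m(Q,\pi)=(Q,(\delta,\pr_2)\circ\bar\pi)$.  The map $Q\to Q/L\oplus L$
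whose components are the quotient map and $\pr_2\pi$ is a natural
transformation from $m$ to $su$.  The map $\pi$ is a natural transformation
from $m$ to the constant functor at $(L\oplus L,(\delta,\pr_2))$.  So $|su|$
is null-homotopic, and hence so is $|s|$.
\end{proof}

\begin{cor}\label{cor:nvect}
There are equivalences of commutative ring spectra
$\bar\V_n\simeq K^{n-1}(ku)$ for all $n\geq1$.\qed
\end{cor}

\section{The dimension tower}\label{sec:tower}

Until the proof of Addendum~\ref{add:main}, all commutative ring spectra are
connective.

\subsection{Tori}
For a space $Y$, let $Y\otimes R$ be the colimit of the constant $Y$-shaped
diagram with value $R$ in commutative ring spectra.  We call the map
$Y\otimes R\to R$ induced by $Y\to*$ the \emph{collapse map}.  There is a
natural $S^1$-equivariant equivalence $THH(R)\simeq S^1\otimes R$
\cite{MSV}, \cite[IV.2]{NS}, and the multiplication in
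Definition~\ref{def:tower} is the collapse map.  The trace is a natural map
of commutative ring spectra that factors through $THH(R)^{hS^1}$
\cite{BGT}.  In other words, it is an equivariant map
$K(R)\to S^1\otimes R$ for the trivial action on $K(R)$.

\begin{lem}\label{lem:torus}
Let $T=(S^1)^n$.  There is a $T$-equivariant map of commutative ring spectra
$K^n(R)\to T\otimes R$, for the trivial action on the source, whose
composite with the collapse map is $d^n$.
\end{lem}

\begin{proof}
Given such a map for $n$, the composite
$$
K(K^n(R))\lra S^1\otimes K^n(R)\lra S^1\otimes(T\otimes R)
\simeq(S^1\times T)\otimes R
$$
is $(S^1\times T)$-equivariant.  Collapsing first $S^1$ and then $T$ gives
$d^n\circ d_{K^n(R)}=d^{n+1}$.
\end{proof}

\subsection{Components}
Let $X=\lim X_i$ be the profinite set of components of $\Spec\pi_0R$, and
put
$$
\bS_R=\colim_i\prod_{X_i}\bS\,.
$$
Then $\pi_0\bS_R$ is the ring $\Z^X$ of locally constant functions
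$X\to\Z$.  Each finite product of spheres is \'etale over $\bS$, so the
space of commutative ring maps out of $\bS_R$ is the discrete set of ring
homomorphisms on $\pi_0$ \cite[\S7.5]{HA}.  The idempotents of $\pi_0R$
therefore determine a natural map $\bS_R\to R$.  Under the hypothesis of
Theorem~\ref{thm:main} this is the unit map $\bS\to R$.

\begin{defn}
Let $C(R)$ be the cofiber of $\bS_R\to R$.  We say that $R$ is
\emph{normalized} if $\Z^X\to\pi_0R$ is an isomorphism.
\end{defn}

Note that $C(R)$ is $1$-connective when $R$ is normalized.

\begin{lem}\label{lem:pi0}
\begin{enumerate}
\item The dimension map induces an equivalence $\bS_{K(R)}\to\bS_R$.
\item If $R$ is normalized, then so is $K(R)$.
\item For every $R$ there is a normalized $R^\flat$ such that, for all
$n\geq0$, the map $d^{n+1}\:K^{n+1}(R)\to R$ factors through
$d^n\:K^n(R^\flat)\to R^\flat$ in commutative ring spectra.
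\end{enumerate}
\end{lem}

\begin{proof}
We have $K_0(R)=K_0(\pi_0R)$, and $\pi_0d$ is the composite of the rank
homomorphism $K_0(\pi_0R)\to\Z^X$ with $\Z^X\to\pi_0R$.  The rank is
surjective with nil kernel \cite[II.4]{W}.  Both homomorphisms are therefore
bijective on idempotents, which proves (1).  The ring $\Z^X$ is a filtered
colimit of finite products of copies of $\Z$, so its rank homomorphism is an
isomorphism.  This proves (2).

For (3), let $R^\flat=R\times_{H\pi_0R}H\Z^X$, with projection
$g\:R^\flat\to R$.  It is normalized.  A ring map from a connective ring
spectrum to a discrete ring is determined by its effect on $\pi_0$, so the
rank provides a map $f\:K(R)\to R^\flat$ with $gf\simeq d_R$.  By naturality
of $d^n$ we get
$$
d^{n+1}_R\simeq g\circ f\circ d^n_{K(R)}\simeq
g\circ d^n_{R^\flat}\circ K^n(f)\,.\qedhere
$$
\end{proof}

\section{Euler class lemmata}\label{sec:euler}

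Fix a prime $p$ and a torus $T=(S^1)^n$.  By a \emph{$T$-module} we mean an
$H\Z$-module with an action of $T$.  A class $f$ of degree $2e$ in the
polynomial ring $H^*(BT;\Z)=\Z[t_1,\dots,t_n]$ is a map of $T$-modules
$H\Z\to\Sigma^{2e}H\Z$.  Smashing with it over $H\Z$ gives a natural map
$f\:M\to\Sigma^{2e}M$ for every $T$-module $M$.

\begin{defn}
A $T$-module $M$ is \emph{$p$-negligible} if there is a homogeneous
polynomial $f$, nonzero modulo $p$, such that $f\:M\to\Sigma^{2e}M$ is null
as a map of $T$-modules.
\end{defn}

\begin{lem}\label{lem:ext}
If $M'\to M\to M''$ is a cofiber sequence of $T$-modules with $M'$ and $M''$
$p$-negligible, then $M$ is $p$-negligible.
\end{lem}

\begin{proof}
Suppose that $f'$ is null on $M'$ and $f''$ is null on $M''$.  The action of
$f''$ on $M$ lifts to a suspension of $M'$, so $f'f''$ is null on $M$.  The
product is nonzero modulo $p$ because $\bF_p[t_1,\dots,t_n]$ is a domain.
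\end{proof}

\begin{lem}\label{lem:trivial}
Let $g\:P\to Y$ be a map of $T$-modules, where $T$ acts trivially on $P$ and
on $Y$.  If $g$ factors through a $p$-negligible $T$-module, then its
underlying map of $H\Z$-modules is annihilated by an integer prime to~$p$.
\end{lem}

\begin{proof}
Let $F$ be the $H\Z$-module of $H\Z$-linear maps from $P$ to $Y$.  Since the
actions are trivial, the spectrum of $T$-module maps is $F^{BT}$.  Like
every $H\Z$-module, $F$ is equivalent to $\prod_i\Sigma^iH\pi_iF$.  Hence
$$
\pi_{-j}F^{BT}\cong\prod_iH^{i+j}(BT;\pi_iF)\,,
$$
compatibly with the action of $H^*(BT;\Z)$.  The component $g_0\in\pi_0F$ of
$g$ in the factor $i=0$ is its underlying map.  By hypothesis $fg=0$ for
some $f\in H^{2e}(BT;\Z)$ that is nonzero modulo $p$.  The component of $fg$
in the factor $i=0$ is
$$
f\otimes g_0\in H^{2e}(BT;\Z)\otimes\pi_0F\,.
$$
So every coefficient of $f$ annihilates $g_0$, and one of these coefficients
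is prime to $p$.
\end{proof}

Let $T$ act on $T^w$ by simultaneous translation, and let $\Sigma_w$ permute
the factors.  These actions commute.

\begin{lem}\label{lem:fourier}
Let $E$ be an $H\Z$-module with an action of $\Sigma_w$.  If $p^n$ does not
divide $w$, then the $T$-module $M=(T^w_+\wedge E)_{h\Sigma_w}$ is
$p$-negligible.
\end{lem}

\begin{proof}
For each character $\chi\:T\to\mathbb C^\times$ consider the function
$$
s_\chi\:T^w\lra\mathbb C\,,\qquad
s_\chi(z_1,\dots,z_w)=\chi(z_1)+\dots+\chi(z_w)\,.
$$
It is $\Sigma_w$-invariant, and it is $T$-equivariant if $T$ acts on
$\mathbb C$ through $\chi$.

We claim that the functions $s_\chi$ for which $\chi$ is nontrivial on
$T[p]\cong(\Z/p)^n$ have no common zero.  Suppose that $z$ were one.  The
numbers $s_\chi(z)$ are the Fourier coefficients of the measure
$\mu=\delta_{z_1}+\dots+\delta_{z_w}$ on $T$.  Translation by $a\in T[p]$
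multiplies $s_\chi(z)$ by $\chi(a)$.  This changes none of the coefficients,
since for each $\chi$ either $\chi(a)=1$ or $s_\chi(z)=0$.  So $\mu$ is
$T[p]$-invariant.  As $T[p]$ acts freely on $T$, the total mass $w$ is then
divisible by $p^n$, contrary to assumption.

By compactness of $T^w$, there are finitely many characters
$\chi_1,\dots,\chi_e$, all nontrivial on $T[p]$, such that
$$
s=(s_{\chi_1},\dots,s_{\chi_e})\:T^w\lra V=\chi_1\oplus\dots\oplus\chi_e
$$
vanishes nowhere.  The maps $z\mapsto(z,\lambda s(z))$, for
$0\leq\lambda\leq\infty$, form a $(T\times\Sigma_w)$-equivariant
null-homotopy of the zero section $T^w_+\to T^w_+\wedge S^V$.  Smash with
$E$ and pass to homotopy orbits for $\Sigma_w$, which acts trivially on $V$.
We find that $M\to M\wedge S^V$ is null as a map of $T$-modules.

The Thom isomorphism $H\Z\wedge S^V\simeq\Sigma^{2e}H\Z$ identifies this map
with the action of the Euler class $f=c_1(\chi_1)\cdots c_1(\chi_e)$.  The
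first Chern class is an isomorphism from the character group to
$H^2(BT;\Z)$, and a character that is nontrivial on $T[p]$ is not a $p$-th
power.  So each factor of $f$ is nonzero modulo $p$, and hence so is $f$.
\end{proof}

\section{The homology of the iterated dimension map}\label{sec:key}

We first recall the filtration by powers of the augmentation ideal, from
\cite[\S4]{HH} and \cite[\S2]{KP}.  Let $\Lambda$ be a commutative ring, and
let $B$ be an augmented commutative $H\Lambda$-algebra with augmentation
ideal $I(B)$.  There is a natural tower of $H\Lambda$-modules
$$
I(B)\lra\dots\lra I(B)/I^3\lra I(B)/I^2\lra I(B)/I^1=0
$$
with the following properties.
\begin{enumerate}
\item[(a)] The indecomposables $Q(B)=I(B)/I^2$ define a colimit preserving
functor from augmented algebras to modules.
\item[(b)] The fiber of $I(B)/I^{w+1}\to I(B)/I^w$ is naturally equivalent
to $(Q(B)^{\wedge w})_{h\Sigma_w}$, where the smash power is formed over
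$H\Lambda$.
\item[(c)] If $I(B)$ is $c$-connective with $c\geq1$, then the fiber of
$I(B)\to I(B)/I^w$ is $wc$-connective.
\end{enumerate}
Here $I(B)/I^w$ is the derived base change of the nonunital algebra $I(B)$
to the truncation of the commutative operad in arities less than $w$.  The
fiber in (c) is a bar construction whose terms are sums of homotopy orbits
of smash powers of $I(B)$ with at least $w$ factors.  This accounts for its
connectivity.

The following estimate is the heart of the paper.

\begin{prop}\label{prop:key}
Let $D=\Z_{(p)}$, or let $D=\Z$ and $p=2$.  Suppose that $R$ is normalized
and that $HD\wedge C(R)$ is $c$-connective, where $c\geq1$.  Then the map
$$
HD\wedge C(K^n(R))\lra\tau_{<p^nc}\bigl(HD\wedge C(R)\bigr)
$$
induced by $d^n$ is null as a map of $H\Z$-modules.
\end{prop}

\begin{proof}
Put $A=HD\wedge R$ and $\Lambda=D\otimes\pi_0\bS_R$.  Then $A$ is a
commutative algebra over $HD\wedge\bS_R=H\Lambda$.  Since $R$ is normalized,
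$\pi_0A=\Lambda$.  Truncation therefore defines an augmentation of $A$, with
$I(A)\simeq HD\wedge C(R)$.

Let $T=(S^1)^n$, and let $B=T\otimes_\Lambda A$ be the colimit of the
constant $T$-shaped diagram with value $A$ in augmented commutative
$H\Lambda$-algebras.  By (a) there is an equivariant equivalence
$Q(B)\simeq T_+\wedge Q(A)$.  By (b) the $w$-th layer in the tower of $B$ is
the $T$-module
$$
\bigl(T^w_+\wedge Q(A)^{\wedge w}\bigr)_{h\Sigma_w}\,.
$$
Let $q\geq p$ be a prime and put $v=q^n$.  Lemma~\ref{lem:fourier} shows
that the layers with $1\leq w<v$ are $q$-negligible.  By
Lemma~\ref{lem:ext}, so is $I(B)/I^v$.

Let $P=HD\wedge K^n(R)$, with the trivial action.  Lemma~\ref{lem:torus}
gives an equivariant map $P\to HD\wedge(T\otimes R)\to B$.  Compose it with
the projection $B\to B/H\Lambda\simeq I(B)$ and with the map of towers
induced by the collapse $B\to A$.  The result is a sequence of maps of
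$T$-modules
$$
P\lra I(B)/I^v\lra I(A)/I^v\,,
$$
in which the last term has the trivial action.  By
Lemma~\ref{lem:trivial}, the underlying composite is annihilated by an
integer prime to $q$.  By naturality of the tower, this composite is
$$
P\xrightarrow{HD\wedge d^n}A\lra I(A)\lra I(A)/I^v\,.
$$
Since $v\geq p^n$, property (c) shows that the last map is an equivalence
after applying $\tau_{<p^nc}$.

Thus the homotopy class of $P\to\tau_{<p^nc}I(A)$ is annihilated by an
integer prime to $q$, for every prime $q\geq p$.  This class lies in a
$D$-module, and every maximal ideal of $D$ is generated by such a prime.
Hence the class is zero.  Finally, $K^n(R)$ is normalized by
Lemma~\ref{lem:pi0}, so $P\to HD\wedge C(K^n(R))$ is split surjective.  The
proposition follows.
\end{proof}

\section{Convergence to the sphere}\label{sec:conv}

Let $J$ be the fiber of the unit $\bS\to H\Z$.  It is $1$-connective.

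\begin{lem}\label{lem:adams}
Let $C_s\to\dots\to C_1\to C_0$ be maps of spectra such that each composite
$$
C_{i+1}\lra C_i\lra\tau_{\leq k}(H\Z\wedge C_i)
$$
is null.  Let $Y$ be a bounded below CW spectrum of dimension at most $k$.
Then for every map $Y\to C_s$ the composite $Y\to C_0$ lifts to
$J^{\wedge s}\wedge C_0$.
\end{lem}

\begin{proof}
Suppose that we have found a lift $Y\to J^{\wedge a}\wedge C_{i+1}$.  By
hypothesis its composite with
$$
J^{\wedge a}\wedge C_{i+1}\lra J^{\wedge a}\wedge C_i
\lra J^{\wedge a}\wedge H\Z\wedge C_i
$$
factors through the smash product of $J^{\wedge a}$ with a
$(k+1)$-connective spectrum.  It is therefore null for dimension reasons.
So the map $Y\to J^{\wedge a}\wedge C_i$ lifts to
$J^{\wedge(a+1)}\wedge C_i$, and the lemma follows by induction.
\end{proof}

Combining this with Lemma~\ref{lem:pi0} and Proposition~\ref{prop:key} gives
the general form of our main result.

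\begin{thm}\label{thm:conv}
Let $R$ be a connective commutative ring spectrum.  If $n\geq N(k)$, then
the composite
$$
C(K^n(R))\lra C(R)\lra\tau_{\leq k}C(R)
$$
is null, and the truncation $\bS_R\to\tau_{<k}\bS_R$ extends to a map of
spectra $K^n(R)\to\tau_{<k}\bS_R$.  The natural map
$$
\bS_R\lra\holim_nK^n(R)
$$
is an equivalence of commutative ring spectra.
\end{thm}

\begin{proof}
Let $\ell=\lfloor\log_2k\rfloor+1$, so that $2^\ell>k$ and $N(k)=k\ell+1$.
Assume first that $R$ is normalized, and put $C_i=C(K^{i\ell}(R))$.  All the
iterates $K^m(R)$ are normalized, so Proposition~\ref{prop:key} applies to
each of them with $D=\Z$ and $c=1$.  It shows that $C_k\to\dots\to C_0$
satisfies the hypothesis of Lemma~\ref{lem:adams}.

Give $C_k$ a CW structure with cells in positive dimensions, and let $Y$ be
its $k$-skeleton.  The map $Y\to C_0$ lifts to the $(k+1)$-connective
spectrum $J^{\wedge k}\wedge C_0$, so it is null.  Hence $C_k\to C_0$
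factors through $C_k/Y$, which is $(k+1)$-connective, and
$C_k\to\tau_{\leq k}C_0$ is null.  This proves the first claim for
normalized $R$ and $n\geq k\ell$.  For general $R$ and $n\geq k\ell+1$ it
follows from Lemma~\ref{lem:pi0}(3).

By Lemma~\ref{lem:pi0}(1) we have a tower of cofiber sequences
$$
\bS_R\lra K^n(R)\lra C(K^n(R))\lra\Sigma\bS_R
$$
with constant outer terms.  The last map factors through $C(R)$.  For
$n\geq N(k)$ its composite with
$\Sigma\bS_R\to\tau_{\leq k}\Sigma\bS_R=\Sigma\tau_{<k}\bS_R$ is therefore
null.  That composite is the obstruction to the asserted extension.

Applying the first claim to every $K^m(R)$ shows that the tower of groups
$\{\pi_jC(K^n(R))\}_n$ is pro-zero for each $j$.  Its limit and its first
derived limit vanish.  Thus $\holim_nC(K^n(R))$ is contractible, which
proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Addendum~\ref{add:main}]
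In the situation of the theorem we have $\bS_R=\bS$.  The map
$K^n(R)\to\tau_{<k}\bS$ provides the splitting in (1).  For (2), the first
claim of Theorem~\ref{thm:conv} for $K^m(R)$ shows that
$\pi_jK^{m+n}(R)\to\pi_jC(K^m(R))$ is zero.  Hence the image in question is
contained in that of $\pi_j\bS$.  The reverse inclusion holds because the
transition maps are unital.

For the addendum, apply Theorem~\ref{thm:conv} to the connective ring
spectrum $K(R)$.  It is nonzero because it admits a ring map to $R$.  So $X$
is nonempty, and any point of $X$ defines a retraction $\bS_{K(R)}\to\bS$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
The spectrum $C(H\Z)_{(p)}=\Sigma J_{(p)}$ is $(2p-2)$-connective.  Put
$b=(2p-2)p^n$.  Apply Proposition~\ref{prop:key} with $D=\Z_{(p)}$ and
$c=2p-2$, and reduce modulo $p$.  The truncation $\tau_{<b}$ does not change
mod $p$ homotopy in degrees less than $b$, so (1) follows.

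Let $M$ be the image of $H_*(K^n(\Z);\bF_p)\to H_*(H\Z;\bF_p)$.  It is a
comodule over the dual Steenrod algebra.  By (1), the quotient $M/\bF_p$ is
concentrated in degrees $\geq b$, so $\Ext^{s,t}(\bF_p,M/\bF_p)=0$ for
$t-s<b$.  The composite $\bF_p\to H_*(K^n(\Z);\bF_p)\to M$ therefore induces
an isomorphism on $\Ext^{s,t}(\bF_p,-)$ for $t-s\leq b-2$.  This proves (2).

For (3) we may assume that $n=s\ell$.  Put $C_i=C(K^{i\ell}(\Z))_{(p)}$.  An
element $x$ in the kernel of the unit is the boundary of a class in
$\pi_{j+1}C_s$.  By Proposition~\ref{prop:key} with $c=1$, and
Lemma~\ref{lem:adams} with $k=j+1$, the image of that class in
$C_0=\Sigma J_{(p)}$ lifts to $J^{\wedge s}\wedge\Sigma J_{(p)}$.  So $x$
lifts to $J^{\wedge(s+1)}_{(p)}$.  The map $J\to\bS$ is zero in mod $p$
homology, and hence $x$ has Adams filtration at least $s+1$.
\end{proof}

\begin{rem}
For $n=1$ and $p$ odd, the range in Theorem~\ref{thm:range}(1) is sharp.
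The connective image of $J$ spectrum maps unitally to the $p$-completion of
$K(\Z)$, and the Steenrod operation $P^p$, of degree $(2p-2)p$, is nonzero
on its bottom cohomology class; see \cite{Ro1}.
\end{rem}

The unit $\bS\to K(\bS)$ is a multiplicative section of the dimension map.
This property characterizes the sphere.

\begin{cor}
Let $R$ be as in Theorem~\ref{thm:main}.  If $d\:K(R)\to R$ admits a section
as a map of commutative ring spectra, then $R\simeq\bS$.
\end{cor}

\begin{proof}
Let $\sigma=\sigma_1$ be a section, and put
$\sigma_{n+1}=K(\sigma_n)\circ\sigma$.  Naturality of $d$ gives
$d^{n+1}\sigma_{n+1}\simeq d^n\sigma_nd\sigma\simeq d^n\sigma_n$, so each
$\sigma_n$ is a section of $d^n$.  By Theorem~\ref{thm:conv} the map
$C(R)\to\tau_{\leq k}C(R)$ is then null for every $k$.  Hence $C(R)$ is
contractible.
\end{proof}

We end by returning to vector bundles.  The ring $\bar\V_n^0(Y)$ consists of
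the homotopy classes of virtual $n$-vector bundles over $Y$, and
$\pi^0_s(Y)$ denotes unreduced stable cohomotopy.

\begin{cor}\label{cor:bundles}
Let $Y$ be a CW complex of dimension less than $k$.  If $n\geq N(k)$, then
$\pi^0_s(Y)\to\bar\V_{n+1}^0(Y)$ is split injective, and for every $m\geq1$
the image of the iterated dimension
$\bar\V_{m+n}^0(Y)\to\bar\V_m^0(Y)$ equals the image of $\pi^0_s(Y)$.  In
particular there is a ring isomorphism
$$
\pi^0_s(Y)\cong\lim_n\bar\V_n^0(Y)\,.
$$
\end{cor}

\begin{proof}
For dimension reasons, maps from $\Sigma^\infty_+Y$ to a spectrum are in
bijection with maps to its truncation $\tau_{<k}$.  The claims now follow
from Corollary~\ref{cor:nvect} and Theorem~\ref{thm:conv}, applied to $ku$
and to $K^{m-1}(ku)$.
\end{proof}

\end{document}
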